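\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{notation}[prop]{Notation}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
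\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Mustata}{Musta\c t\u a}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Minimal log discrepancies on a fixed variety]
{The ascending chain condition for minimal log discrepancies
on a fixed variety with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14B05 (primary), 14E30, 14E18 (secondary)}
\keywords{minimal log discrepancy, lc centre, ascending chain
condition, arc space}

\begin{abstract}
The minimal log discrepancies (mld's) of pairs on a fixed normal
complex variety, of any dimension and with arbitrary singularities,
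are shown to satisfy the ascending chain condition when the
coefficients lie in a set satisfying the descending chain condition.
These mld's are computed by divisors of uniformly bounded discrepancy,
and they depend only on a truncation of bounded order of the ideals
involved. This proves Shokurov's ACC conjecture for a fixed ambient
variety, the boundedness conjecture of \Mustata\ and Nakamura, and the
ideal-adic semicontinuity conjecture of \Mustata. The proof shortens a
valuation of large discrepancy without raising its log discrepancy
with respect to the pair. It rests on a semicontinuity theorem for
cylinders of arcs on varieties with canonical singularities, and it
does not use generic limits.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background: from adjoint ideal sheaves to minimal log
discrepancies}

The analytic adjoint ideal sheaves of Chan (\cite{Chan}) filter a jump
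of multiplier ideal sheaves according to the log-canonical (lc)
centres. They decide whether a pair on a manifold is klt, plt or lc,
and their residue exact sequences recover the inversion of adjunction.
One aim stated in \cite{Chan} is a finer measurement of the
singularities of the minimal model program. For an lc pair, however,
these sheaves record only the valuations of log discrepancy zero. At a
point which is not itself an lc centre, the invariant that the program
requires is the \emph{minimal log discrepancy (mld)}.

Shokurov (\cite{Sho04}) reduces the termination of flips to two
conjectures on mld's. The first, lower semicontinuity, has recently
been proved by Landi (\cite{Landi}). The second is the ACC conjecture
(\cite{Sho88}): in a fixed dimension, the mld's satisfy the ascending
chain condition (ACC) if the coefficients lie in a set satisfying the
descending chain condition (DCC). It is known for surfaces
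(\cite{Ale93}). For lc thresholds, the corresponding statement was
proved first on smooth varieties (\cite{dFEM10}), then on varieties
with bounded singularities (\cite{dFEM11}) and finally in general
(\cite{HMX}).

The ACC for mld's is difficult even when the ambient variety is fixed.
Two further conjectures have been proposed for this case. \Mustata\
conjectured that the mld does not change under perturbations of the
ideal of high order (see \cite{Kaw13}). \Mustata\ and Nakamura
(\cite{MN18}) conjectured that, on any klt germ and for fixed
exponents, it is computed by a divisor of bounded discrepancy. They
proved this for surfaces and for monomial ideals. Kawakita proved that
the log discrepancies form a discrete set when the exponents are fixed
(\cite{Kaw14}), and has treated dimension three (\cite{KawS},
\cite{KawF}). See \cite{CL26} for recent work on a variant for
sub-pairs.

The obstacle lies along the lc centres of positive dimension. For
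example, the mld of $(x^2+y^N)^{1/2}$ at the origin of $\CC^2$ is
computed by the monomial valuations of weights $(k,1)$ for all
$1\le k\le N/2$. As $N$ grows, these run deep into the lc centre
$\{x=0\}$ of the limiting pair. One has to show that such a deep
valuation can always be replaced by a shallow one.

\subsection{Main results}

A \emph{triple} $(X,\Delta,\fa)$ consists of a normal complex variety
$X$, an effective $\RR$-divisor $\Delta$ with $K_X+\Delta$ being
$\RR$-Cartier, and a formal product $\fa=\prod_j\fa_j^{c_j}$ of
non-zero coherent ideals with $c_j>0$. It is said to have
\emph{coefficients in $I$} if $I$ contains all $c_j$ and all non-zero
coefficients of $\Delta$. A \emph{valuation} always means
$v=m\cdot\ord_E$, where $E$ is a prime divisor over $X$ and $m$ is a
positive integer. Write $A_{X,\Delta}(v)$ for $m$ times the log
discrepancy of $E$, and $A_X:=A_{X,0}$.

\begin{definition}
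For a non-empty closed subset $Z\subsetneq X$, set
\[
 \mld_Z(X,\Delta,\fa):=\inf_v a(v),\qquad
 a(v):=A_{X,\Delta}(v)-\sum_jc_j\,v(\fa_j),
\]
where $v$ runs through the valuations centred in $Z$. This is either a
non-negative minimum or $-\infty$. Such a $v$ \emph{computes} the mld
if $a(v)=\mld_Z(X,\Delta,\fa)$ or $a(v)<0$.
\end{definition}

In the following two theorems, $X$ is any normal complex variety and
$I\subset\RR_{>0}$ is any DCC set.

\begin{thm}[see Section \ref{sec:proof-bounded}]\label{thm:bounded}
Fix a resolution $Y_0\to X$. There is a number $C$ such that, for
every triple $(X,\Delta,\fa)$ with coefficients in $I$ and every $Z$,
the number $\mld_Z(X,\Delta,\fa)$ is computed by a prime divisor $E$
with $A_{Y_0}(\ord_E)\le C$.
\end{thm}

When $X$ is klt, a bound on $A_{Y_0}$ is equivalent to a bound on
$A_X$. The conjecture of \Mustata\ and Nakamura is the case where $X$
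is klt, $\Delta=0$, $I$ is finite and $Z$ is a fixed point.

\begin{thm}[see Section \ref{sec:proof-acc}]\label{thm:acc}
Let $(X,\Delta,\fa)$ run through the triples on $X$ with coefficients
in $I$, and let $Z$ run through the non-empty proper closed subsets.
\begin{enumerate}
\item The numbers $\mld_Z(X,\Delta,\fa)$ satisfy the ACC.
\item There is an integer $l$, depending only on $X$ and $I$, such
that
\[
 \mld_Z\Bigl(X,\Delta,\prod\fa_j^{c_j}\Bigr)
 =\mld_Z\Bigl(X,\Delta,\prod\fb_j^{c_j}\Bigr)
\]
whenever $\fa_j+\mathcal I_Z^l=\fb_j+\mathcal I_Z^l$ for all $j$.
\item For each $\alpha\ge0$, the $\alpha$-lc thresholds
$\sup\{t\ge0\mid\mld_Z(X,\Delta,\fa\fb^t)\ge\alpha\}$ of all non-zero
ideals $\fb$ satisfy the ACC.
\end{enumerate}
\end{thm}

\begin{cor}[see Section \ref{sec:families}]\label{cor:families}
Let $(\cX,\cD)\to B$ be a family of pairs over a smooth variety which
admits a simultaneous log-resolution. Then Theorems \ref{thm:bounded}
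and \ref{thm:acc} hold uniformly for the triples $(\cX_b,\cD_b,\fa)$,
where $b\in B$ and $\fa$ has exponents in $I$.
\end{cor}

In the setting of \cite{Chan}, these results apply to the mld at a
point of any potential
$\sum_jc_j\log\sum_i|g_{ji}|^2+O(1)$ with $c_j\in I$ on a complex
manifold, since the $g_{ji}$ can be replaced by polynomials. The
constants then depend only on $I$ and the dimension.

The idea of the proof is as follows. On a small ball around an arc of
a deep valuation $v$, the ideals can be replaced by their Taylor
polynomials of bounded degree. These form a family of finite type. On
a toroidal model of that family, all the relevant orders are linear
functions of a vector of contact orders. Shrinking this vector gives a
shallower valuation, but only for perturbed ideals which depend on the
parameter of the arc. The perturbation is removed by a semicontinuity
theorem (Theorem \ref{thm:semicontinuity}).

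On a smooth variety, that theorem is the semicontinuity of fibre
dimension in a jet space, as used in \cite{EMY}. On a singular variety
the same count is made in a version of Drinfeld's finite-dimensional
model of the arc space (\cite{Dri}). It works once certain discs have
been moved off the singular locus, and they are moved by attaching
rational curves. A link between mld's and orbifold rational curves
appears already in the work of Li and Zhou (\cite{LZ}).

The existence of such curves goes back to Keel and
M\textsuperscript{c}Kernan (\cite{KM}) for surfaces. It is the subject
of the recent preprints \cite{LT}, \cite{CTa}, \cite{CTb} and
\cite{Xu}. Section \ref{sec:curves} and Proposition
\ref{prop:smoothable} may overlap with these works and with
\cite{Landi}, and no priority is claimed for them. They are proved in
full because divisibility of the contact orders is needed here.

\subsection{Further questions}

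\begin{enumerate}
\item The ACC conjecture for unbounded families of ambient varieties
is \emph{not} proved here, and neither is the termination of flips.
Theorem \ref{thm:semicontinuity} needs no boundedness, but the
toroidal model of Section \ref{sec:toroidal} does. It would be
desirable to find a substitute for that model.
\item The constants $C$ and $l$ are obtained by contradiction. It
would be interesting to have explicit values.
\end{enumerate}

Section \ref{sec:prelim} fixes the setup and collects the facts on
arcs which are used later. Section \ref{sec:curves} constructs the
rational curves, and Section \ref{sec:semicontinuity} proves the
semicontinuity theorem. Valuations are shortened in Section
\ref{sec:shortening}, which uses nothing from Sections
\ref{sec:curves} and \ref{sec:semicontinuity} except the statement of
Theorem \ref{thm:semicontinuity}. The main results are deduced in
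Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Varieties are quasi-projective over $\CC$. The terminology for
singularities follows \cite{Kol13}.

\begin{notation}
Set $R:=\CC[[\tau]]$. An \emph{arc} is an $R$-point, and its
\emph{$\ell$-jet} is its reduction modulo $\tau^\ell$. A
\emph{cylinder} is the set of arcs whose $\ell$-jets lie in a given
constructible set, for some $\ell$. On a smooth $R$-scheme, the
codimension and the irreducibility of a cylinder are those of this
constructible set. The \emph{contact vector} of an arc with an snc
divisor $\sum E_i$ is the vector $m=(m_i)$ of its orders along the
$E_i$. For $H=\sum h_iE_i$, write $m\cdot H:=\sum m_ih_i$.
\end{notation}

\subsection{Basic setup}\label{sec:setup}

The following data are fixed in Sections \ref{sec:prelim},
\ref{sec:semicontinuity} and \ref{sec:shortening}.
\begin{enumerate}
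\item $X\subset\CC^N$ is an affine variety of dimension $n$ with
canonical singularities, and $\omega$ is a nowhere vanishing section
of $rK_X$.
\item $z=(z_1,\dots,z_n)\colon X\to\CC^n$ is a finite surjection,
$y\in\cO(X)$ is a primitive element over $\CC(z)$ with monic minimal
polynomial $\Phi(z,y)$, and $J:=\partial\Phi/\partial y$. Thus $X$ is
the normalisation of $\{\Phi=0\}$, the map $z$ is \'etale where
$J\ne0$, and $J\cdot\cO(X)\subset\CC[z,y]$.
\item $h:=(dz_1\wedge\dots\wedge dz_n)^{\otimes r}/\omega\in\cO(X)$.
It divides $J^{c_0}$ for some integer $c_0\ge1$.
\item $\pi\colon Y\to X$ is a projective log-resolution of
$(X,\{J=0\})$ which is an isomorphism where $J\ne0$.
\end{enumerate}
For an arc $\gamma$ on $X$, set $e(\gamma):=\ord_\gamma J$ and
$\rho(\gamma):=\frac1r\ord_\gamma h$.

\begin{lemma}\label{lem:hensel}
Let $e:=e(\gamma)<\infty$ and $\ell>2e$. Every $u\in R^n$ with
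$u\equiv z(\gamma)\bmod\tau^\ell$ equals $z(\gamma')$ for a unique arc
$\gamma'$ with $y(\gamma')\equiv y(\gamma)\bmod\tau^{\ell-e}$. One has
$g(\gamma')\equiv g(\gamma)\bmod\tau^{\ell-2e}$ for all $g\in\cO(X)$.
\end{lemma}

\begin{proof}
The first claim is Hensel's lemma for $\Phi(u,\cdot)$. The second
follows from $Jg\in\CC[z,y]$.
\end{proof}

\subsection{Log discrepancies of cylinders}

For a cylinder $\cC\subset X(R)$, let $\cC_{e,\rho}$ be the part on
which $e(\cdot)$ and $\rho(\cdot)$ take the finite values $e$ and
$\rho$. By Lemma \ref{lem:hensel}, $z(\cC_{e,\rho})$ is a cylinder in
$R^n$. Define
\[
 A(\cC):=\inf_{e,\rho}\bigl(\codim z(\cC_{e,\rho})-\rho\bigr).
\]
Note that $\cC\subset\cC'$ implies $A(\cC')\le A(\cC)$.

\begin{lemma}\label{lem:cylinders}\
\begin{enumerate}
\item Let $\cU$ be a smooth $R$-scheme of finite type and relative
dimension $n$, and let $\varphi\colon\cU\to X$ be a morphism. Let
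$\cD\subset\cU(R)$ be a cylinder on which $e$, $\rho$ and the order
$r\kappa$ of the relative pluricanonical form $\varphi^*\omega$ are
finite constants. Then $\varphi(\cD)$ is a cylinder and
$A(\varphi(\cD))=\codim\cD+\kappa$.
\item Let $\cC$ be a cylinder of arcs centred in a closed subset
$Z\subsetneq X$, with $A(\cC)<\infty$, on which $\ord\fa_j\ge b_j$.
Then there is a valuation $v$ centred in $Z$ with $v(\fa_j)\ge b_j$
and $A_X(v)\le A(\cC)$. In particular, $A(\cC)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobian of $z\circ\varphi$ has order $\kappa+\rho$ on $\cD$. By
Hensel's lemma the image of $\cD$ is a cylinder, and on jets of high
order the fibres are finite unions of affine spaces of dimension
$\kappa+\rho$ (this is the computation of \cite[Lemma 3.4]{DL}).
Together with Lemma \ref{lem:hensel}, this gives (1).

Applying (1) to $Y$, one finds an irreducible cylinder
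$\cD\subset Y(R)$ over $\cC$ on which $K_{Y/X}$ has constant order
$\kappa$, with $\codim\cD+\kappa=A(\cC)$. By \cite{ELM}, the generic
order along $\cD$ is a valuation $v$ with $A_Y(v)\le\codim\cD$. This
gives (2); one has $A_X(v)\ge1$ since $X$ is canonical.
\end{proof}

A set $\varphi(\cD)$ as in (1), with $\cD$ irreducible, is called a
\emph{cell}.

\begin{lemma}\label{lem:jets}
Let $v$ be a valuation centred in $Z\subsetneq X$ and let $\fa_j$ be
finitely many ideals. There are an arc $\gamma$ and integers
$0\le r_1\le\dots\le r_n$ such that, with
$\delta(\ell):=\sum_i\max\{\ell-r_i,0\}$, the following hold for all
$\ell\ge1$.
\begin{enumerate}
\item There is a cell $\cC$ of arcs congruent to $\gamma$ modulo
$\tau^\ell$ on which $\ord\fa_j\ge v(\fa_j)$, with
$A(\cC)\le A_X(v)+\delta(\ell)$.
\item Given integers $b_j$, let $\cC'$ be the cylinder of all arcs
congruent to $\gamma$ modulo $\tau^\ell$ with $\ord\fa_j\ge b_j$. If
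$A(\cC')<\infty$, there is a valuation $v'$ centred in $Z$ with
$v'(\fa_j)\ge b_j$ and $A_X(v')\le A(\cC')-\delta(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=m\cdot\ord_F$, where $F$ is a component of an snc divisor on
a resolution $Y'$ of $X$ which contains the exceptional locus and
$\{J=0\}$. Let $\cD\subset Y'(R)$ be the irreducible cylinder of arcs
having contact $m$ with $F$ and $0$ with the other components. Its
image in $X(R)$ is a cell with $A=A_X(v)$. Let $k_0\subset\CC$ be a
countable algebraically closed field over which all the data are
defined, and take $\gamma\in\cD$ generic over $k_0$.

The tangent spaces at $\gamma$ to the sets of jets of $\cD$ are the
images of the free $R$-module $\gamma^*T_{Y'}(-\log F)$. Let
$\tau^{r_i}$ be the elementary divisors of its injection into
$\gamma^*T_{\CC^N}=R^N$. The differential of the map from $\cD$ to the
$\ell$-jets of $\CC^N$ then has rank $\delta(\ell)$ at $\gamma$. By
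generic smoothness, the image of this map has dimension
$\delta(\ell)$. A component of the fibre through $\gamma$ gives (1).

It also follows that the $\ell$-jet $\xi$ of $\gamma$ in $\CC^N$ has
transcendence degree $\delta(\ell)$ over $k_0$. Let
$\cD'\subset Y(R)$ be defined by $\ord\mathcal I_Z\ge1$, by
$\ord\fa_j\ge b_j$ and by a contact vector with $\pi^{-1}\{J=0\}$, and
let $\kappa$ be the order of $K_{Y/X}$ on it. For a suitable contact
vector, the fibre of $\cD'$ over $\xi$ has codimension
$A(\cC')-\kappa$ in $Y(R)$. As $\cD'$ is defined over $k_0$, one gets
$\codim\cD'\le A(\cC')-\kappa-\delta(\ell)$. Lemma
\ref{lem:cylinders} now gives (2).
\end{proof}

\section{Rational curves on orbifolds}\label{sec:curves}

The setup of Section \ref{sec:setup} is not in force in this section.

\subsection{Curves with divisible contact orders}

\begin{thm}\label{thm:uniruled}
Let $Y$ be a projective manifold and let
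$\Delta=\sum(1-\frac1{k_j})D_j$ have snc support, with
$k_j\in\ZZ_{>0}\cup\{\infty\}$. Suppose that $K_Y+\Delta$ is not
pseudo-effective. Then a general point of $Y$ lies on a non-constant
$f\colon\mathbb A^1\to Y$ such that each $f^*D_j$ is divisible by
$k_j$ (and is zero if $k_j=\infty$).
\end{thm}

\begin{proof}
The proof is by induction on $n=\dim Y$. Let $\cY$ be the stack of
$k_j$-th roots of the $D_j$ with $k_j<\infty$, let $D_\infty$ be the
sum of the other $D_j$, and set $T:=T_\cY(-\log D_\infty)$.

\smallskip\noindent\emph{Step 1: a curve on which $T$ is semistable.}
One may replace $Y$ by any log-resolution of $(Y,\Delta)$, giving the
exceptional divisors the coefficient $1$. By \cite[Cor.~1.3.3]{BCHM},
applied after adding a small ample divisor, there is a birational
contraction of $Y$ onto a Mori fibre space, on which the transform of
$K_Y+\Delta$ has negative degree for some polarisation. After
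resolving this contraction and perturbing the polarisation, one has
$(K_Y+\Delta)\cdot H^{n-1}<0$ for an ample divisor $H$ on $Y$. Let
$\chi\colon Y^\sharp\to\cY$ be a smooth Kawamata cover, Galois over
$Y$.

Suppose that $\chi^*T$ is not $\chi^*H$-semistable. Its maximal
destabilising subsheaf is saturated, Galois-invariant and of positive
slope. By \cite[Thm.~1.4]{CP19}, it defines a foliation $\cF$ on $Y$
with algebraic leaves, of rank between $1$ and $n-1$. The determinant
of the subsheaf is $-\chi^*(K_\cF+\Delta^{\mathrm{hor}})$, where
$\Delta^{\mathrm{hor}}$ is the part of $\Delta$ which is not
$\cF$-invariant. Hence $K_\cF+\Delta^{\mathrm{hor}}$ is not
pseudo-effective. This remains true on a log-resolution on which $\cF$
is given by a fibration; let $F$ be its general fibre. If
$K_F+\Delta|_F$ were pseudo-effective, then
$K_\cF+\Delta^{\mathrm{hor}}$ would be so too
(\cite[Thm.~2.11]{CP15}; see also \cite[\S3]{CP19}). The induction
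hypothesis therefore applies to $F$ and proves the theorem.

Assume from now on that $\chi^*T$ is semistable. The
Mehta--Ramanathan theorem gives a smooth projective curve of some
genus $g$ and a map from it to $\cY$, not into $\supp\Delta$, such
that the pull-back of $T$ is semistable of degree $d_0>0$.

\smallskip\noindent\emph{Step 2: raising the degree.}
Following Mori, reduce modulo a large prime $p$ and compose with the
Frobenius morphism of the curve. The pull-back $V$ of $T$ now has
degree $d=pd_0$, and $\mu_{\max}(V)-\mu_{\min}(V)\le2ng$ by \cite{SB}.
Let $m$ be the largest even integer with $m\le d/n-(2n+2)g$. Then
\begin{equation}\label{eq:free}
 H^1\bigl(V(-p_1-\dots-p_m)\bigr)=0
\end{equation}
for any points $p_i$. As $d-nm$ is bounded independently of $p$, one
may assume that
\begin{equation}\label{eq:count}
 d+n-nm<m/2 .
\end{equation}
Consider the maps to $\cY$ for which the components of $D_\infty$ pull
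back to prescribed combinations of marked points. Their deformations
are controlled by $H^0(V)$ and $H^1(V)$. Hence the curve and the map
lift to characteristic $0$, and \eqref{eq:free} persists for general
points $p_i$. One obtains a complex curve $C$ of genus $g$ and a
family of maps $f\colon C\to\cY$ of degree $d$, in which $f^*D_j$ is
constant when $k_j=\infty$, such that
$(f,(p_i))\mapsto((p_i),(f(p_i)))\in C^m\times Y^m$ is dominant.

\smallskip\noindent\emph{Step 3: a degeneration.}
Let $((p_i),(x_i))$ be the generic point of $C^m\times Y^m$. Over a
finite extension $K$ of $\CC(C^m\times Y^m)$ there is a member $f$ of
the family with $f(p_i)=x_i$. Take a prime divisor over $C^m$ with
centre $\{p_1=p_2,\dots,p_{m-1}=p_m\}$ and form its product with
$Y^m$. Extend the resulting valuation to $K$, with valuation ring $O$
and uniformiser $s$. The specialisations of the $x_i$ are still
independent generic points of $Y$.

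After enlarging $K$, the map $(C_K,(p_i))\to C\times Y$ extends to a
stable map $S^+\to C\times Y$ over $O$ whose components and nodes are
defined over the residue field. Its special fibre is $C$ with trees of
rational curves attached. Let $S^+\to S$ contract all the rational
tails which carry no marked point. The special fibre $S_0$ of $S$ is a
nodal curve with $m/2$ trees, one for each pair $p_{2i-1},p_{2i}$.
Each tree has a \emph{leaf}, i.e.~a rational component containing only
one node, and every leaf carries a marked point.

Choose a frame $\partial_1,\dots,\partial_n$ of $T_Y$ on an open
subset of $Y\setminus\supp\Delta$. Let $\delta_{ia}$ be the derivation
of $K$ which extends $\partial_a$ on the $i$-th factor of $Y^m$. On
$\CC(C^m\times Y^m)$ it preserves the valuation ring and kills a
uniformiser. As the characteristic is $0$, it therefore preserves both
$O$ and $sO$. Extend it to $C_K$ by letting it kill $\CC(C)$. Away
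from the nodes, the component of $S_0$ through $p_i$ has a coordinate
$u=(w-w(p_i))/\lambda$, where $w$ is a local coordinate on $C$ and
$\lambda\in sO$. Each of the above derivations $\delta$ satisfies
$\delta u=-(\delta\lambda/\lambda)u$. Hence they are all regular on
$S$ along such a component, away from the nodes.

Write $V:=f^*T$ on $C_K$. The derivatives $\delta_{ia}f$ are sections
of $V$. Let $\cG$ be the $\cO_S$-submodule of the direct image of $V$
which they generate. It is coherent and flat over $O$. The value of
$\delta_{ia}f$ at $p_j$ is $\partial_a$ if $j=i$ and is $0$ otherwise.
Hence $\cG=f^*T$ near the marked points, and the sections of
$\cG_0:=\cG/s\cG$ surject onto the sum of its fibres at these points.

Let $l_1$ be the length of $V/\cG_K$, and let $l_2$ be the length of
the maximal subsheaf $\cG_{\mathrm{tor}}\subset\cG_0$ of finite
length. The above shows that $h^0(\cG_0)\ge nm+l_2$. Since $\cG_0$ is
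globally generated and of rank $n$ on every component, there is a map
$\cO_{S_0}^n\to\cG_0$ with finite cokernel, so $h^1(\cG_0)\le ng$. By
flatness, $h^0(\cG_0)-h^1(\cG_0)=d+n(1-g)-l_1$. Therefore
\[
 l_1+l_2\le d+n-nm .
\]
By \eqref{eq:count}, there is a leaf whose complement
$\Gamma\cong\mathbb A^1$ of the node meets neither
$\supp\cG_{\mathrm{tor}}$ nor the closure of $\supp(V/\cG_K)$.

\smallskip\noindent\emph{Step 4: the leaf is the required curve.}
Let $B$ be the local ring of $S$ at a closed point of $\Gamma$; it is
regular of dimension $2$. On its punctured spectrum $U$, the map $f$
is a morphism to $\cY\setminus D_\infty$, and $\cG=f^*T$. The stalk of
$\cG$ has depth $2$, so it equals $H^0(U,f^*T)$. Let $\partial$ be a
$\CC$-derivation of $B$ with $\partial s=1$. Then
$\partial f=\sum b_{ia}\,\delta_{ia}f$ for some $b_{ia}\in B$. The
derivation
\[
 \theta:=\partial-\sum b_{ia}\,\delta_{ia}
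\]
kills $f^*\CC(Y)$, and $\theta s$ is a unit. By Zariski's lemma (see
\cite{Lip}), one has $\widehat B=B_0[[s]]$, where $B_0:=\ker\theta$ is
a discrete valuation ring, and $\theta$ is a unit multiple of
$\partial/\partial s$. Hence $f^*\CC(Y)$ lies in the fraction field of
$B_0$, and $f$ factors through a morphism $\Spec B_0\to Y$.

It follows that $f\colon S\dashrightarrow Y$ is a morphism along
$\Gamma$. Moreover, on $\Spec\widehat B$ each $f^*D_j$ is a multiple
of the divisor of a uniformiser of $B_0$, which is transversal to
$\Gamma$. The multiple can be read off on $C_K$, so it is divisible by
$k_j$, and is zero if $k_j=\infty$. By stability, no tail of $S^+$ has
been contracted into $\Gamma$. Since distinct marked points have
distinct images, stability then shows that $f|_\Gamma$ is not
constant. This curve passes through the generic point of $Y$, and
spreading it out completes the proof.
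\end{proof}

\subsection{Curves in exceptional divisors}

An \emph{orbifold} is a smooth separated Deligne--Mumford stack with
trivial generic stabiliser. A \emph{free rational curve} on it is a
non-constant map from $\PP^1$ under which the tangent bundle pulls
back to a nef bundle. As on varieties (\cite[\S II.3]{Kol96}), a
rational curve through a very general point is free. A general
deformation of a free curve avoids a given closed subset of
codimension $2$ and is transversal to a given divisor.

A boundary $\sum(1-\frac1{k_j})D_j$ with $k_j\in\ZZ_{>0}$ is called
\emph{standard}. An \emph{orbifold model} of a pair with standard
boundary is an orbifold which agrees, outside closed subsets of
codimension $2$ on both sides, with the stack of $k_j$-th roots of the
$D_j$ over the snc locus.

\begin{prop}\label{prop:curves}
Let $(X,\Delta)$ be a klt pair with standard boundary, and let
$\pi\colon Y\to X$ be a projective log-resolution.
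\begin{enumerate}
\item The exceptional divisors $E_1,\dots,E_l$ can be ordered, and
positive integers $k_1,\dots,k_l$ can be chosen, such that each pair
\begin{equation}\label{eq:pairs}
 \Bigl(Y\setminus\bigcup_{i<j}E_i,\;\;
 \pi_*^{-1}\Delta+\sum_{i\ge j}\bigl(1-\tfrac1{k_i}\bigr)E_i\Bigr),
 \qquad 1\le j\le l,
\end{equation}
has an orbifold model $\cW_j\to X$ with the following property. The
divisor $\cE_j\subset\cW_j$ over $E_j$ is smooth, and its general
point lies on a curve $\sigma\colon\PP^1\to\cE_j$ with
$\sigma^*T_{\cE_j}$ nef and $\deg\sigma^*\cO(\cE_j)=-1$.
\item If $X$ is projective and $K_X+\Delta$ is not pseudo-effective,
then every orbifold model of $(X,\Delta)$ carries a free rational
curve.
\end{enumerate}
\end{prop}

\begin{proof}
Both claims are proved by induction on $\dim X$.

(1) Over $X$, the divisor $K_Y+\pi_*^{-1}\Delta+\sum E_i$ is
$\QQ$-linearly equivalent to a combination of all the $E_i$ with
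positive coefficients. By \cite[Thm.~1.8]{Bir}, its MMP over $X$ with
scaling of an ample divisor terminates and contracts exactly the
$E_i$. Number them in the order in which they are contracted, and let
$Y_j\to Y_j'$ be the divisorial contraction of $E_j$. Let $\Delta_j$
be the transform on $Y_j$ of
$\pi_*^{-1}\Delta+\sum_{i>j}(1-\frac1{k_i})E_i$. There is a number
$k_*$ such that, if all $k_i\ge k_*$, then each $(Y_j,E_j+\Delta_j)$
is plt with $-(K_{Y_j}+E_j+\Delta_j)$ ample over $Y_j'$.

Suppose that $k_i\ge k_*$ has been chosen for all $i>j$. Consider a
codimension $2$ point of $Y_j$ lying on $E_j$. By the classification
of plt surface pairs (\cite[\S3.3]{Kol13}), $(Y_j,E_j)$ is there a
cyclic quotient, \'etale in codimension $1$, of a smooth variety with
a smooth divisor. The coefficients of $\Delta_j$ are at least
$\frac12$, so on this cover $\Delta_j$ has at most one branch, which
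is smooth and transversal to that divisor. Take the canonical stack of
these quotients (\cite[Prop.~2.8]{Vis}) and then the roots along
$\Delta_j$. After discarding a closed subset, this gives an orbifold
model $\cW$ of $(Y_j,\Delta_j)$ in which the divisor $\cE$ over $E_j$
is an orbifold model of $(E_j,\Diff_{E_j}\Delta_j)$.

A component of a general fibre of $E_j\to Y_j'$, with the restricted
boundary, is a klt log Fano pair with standard boundary. Its dimension
is positive and less than $\dim X$. By (2) it carries a free rational
curve $\sigma$, which is also free in $\cE$. The degree of
$\sigma^*\cO(\cE)$ is a negative integer $-k_j$. Composing with a
self-map of $\PP^1$, one may assume that $k_j\ge k_*$. Let $\cW_j$ be
the stack of $k_j$-th roots of $\cE\subset\cW$. The deformations of
$\sigma$ in $\cE$ lift to the required curves.

(2) By Theorem \ref{thm:uniruled}, the root stack of the pair
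\eqref{eq:pairs} with $j=1$ is dominated by images of $\mathbb A^1$.
After composing with a sufficiently divisible power map, they extend
to $\PP^1$. So $\cW_1$ carries a free rational curve. Note that
$\cW_j\setminus\cE_j$ is an orbifold model of the next pair, or of
$(X,\Delta)$ if $j=l$. It thus suffices to show that a free rational
curve $f\colon C\to\cW_j$ of minimal $\cE_j$-degree has
$\cE_j$-degree $0$.

Otherwise one may assume that $f$ meets $\cE_j$ transversally at a
general point $f(q)$. Attach a curve $\sigma\colon P\to\cE_j$ there,
and let $T$ be the pull-back of $T_{\cW_j}$ to $C\cup P$. Then
$H^1(T|_P)=0$, and the image of $H^0(T|_P)$ in $T_q$ is the tangent
space of $\cE_j$. Take $q'\in C\setminus\{q\}$. One has
$H^1(T|_C(-q'))=0$, and a vector field on $C$ vanishing at $q'$
supplies the remaining direction in $T_q$. Hence
$H^1(C\cup P,T(-q'))=0$. So $C\cup P$ can be smoothed to a free
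rational curve, whose $\cE_j$-degree is smaller by $1$. This is a
contradiction.
\end{proof}

\section{Semicontinuity for cylinders}\label{sec:semicontinuity}

\subsection{A finite-dimensional model}

Return to the setup of Section \ref{sec:setup}, and fix an integer
$L\ge c_0+3$. A \emph{germ} at $t\in\CC$ is an arc
$\gamma_t\in X(\CC[[\tau-t]])$ with $e_t:=e(\gamma_t)<\infty$. A
\emph{configuration} is a finite set of germs at distinct points. Its
\emph{datum} is the triple
\[
 q:=\prod_t(\tau-t)^{e_t},\qquad
 u:=(z(\gamma_t))_t\bmod q^L,\qquad
 w:=(y(\gamma_t))_t\bmod q^{L-1},
\]
where $u$ and $w$ are represented by polynomials of least degree. By
Hensel's lemma, the data with $\deg q=e$ form the algebraic set
\[
 \cK_e:=\bigl\{(q,u,w)\;\big|\;
 q\mid J(u,w),\;\;\gcd\bigl(q,J(u,w)/q\bigr)=1,\;\;
 q^L\mid\Phi(u,w)\bigr\}.
\]
It is endowed with the classical topology, and it has the following
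properties.
\begin{enumerate}
\item[(K1)] The map $(q,u,w)\mapsto(q,u)$ has finite fibres, since
$\Phi(u,\cdot)$ has finitely many roots.
\item[(K2)] For $g\in\cO(X)$, the class of $(g(\gamma_t))_t$ modulo
$q^{L-2}$ is a regular function of the datum. Indeed, it is the
quotient of $(Jg)(u,w)/q$ by the unit $J(u,w)/q$.
\item[(K3)] The sum $\sum_t\rho(\gamma_t)$ is locally constant on
$\cK_e$. Indeed, the total orders of $h$ and of $J^{c_0}/h$ are upper
semicontinuous by (K2), and they add up to $c_0e$.
\item[(K4)] If holomorphic maps from a closed disc to $X$ converge
uniformly to a map on whose boundary $J$ has no zero, then the data of
their germs at the zeros of $J$ converge. The datum of a union of
configurations with disjoint supports depends continuously on their
data. Both claims follow from the continuity of Weierstrass division.
\end{enumerate}

\subsection{Smoothable germs}

A germ is \emph{simple} if it meets the reduced divisor $\{J=0\}$
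transversally at a point where both $X$ and this divisor are smooth. A
germ is \emph{smoothable} if its datum is a limit of data of
configurations of simple germs. This depends only on a finite jet of
the germ, and it holds trivially if $e_t=0$. By (K4), one has the
following.
\begin{enumerate}
\item[($*$)] A germ is smoothable if, on a small closed disc, it is a
uniform limit of holomorphic maps all of whose germs are smoothable.
\end{enumerate}

\begin{prop}\label{prop:smoothable}
There is an integer $k\ge1$, independent of $L$, such that every
convergent germ whose contact orders with the $\pi$-exceptional
divisors are all divisible by $k$ is smoothable.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:curves} (1) to $(X,0)$ and set
$k:=k_1\dotsm k_l$. Call an orbifold over $X$ \emph{good} if every
convergent germ which lifts to it is smoothable. Such a germ lifts to
a chart. After a small general translation in the chart, it avoids a
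given subset of codimension $2$ and meets a given divisor
transversally at general points. By ($*$), the variety
$Y\setminus\bigcup E_i$ is good, and goodness is not affected by
changes in codimension $2$. The germs in the statement lift to the
root stack of the pair \eqref{eq:pairs} with $j=1$. It therefore
suffices to show that $\cW_j$ is good if $\cW_j\setminus\cE_j$ is.

By ($*$) again, it is enough to treat a germ $\gamma$ at $0$ which
meets $\cE_j$ transversally at a general point. Let $S$ be the blow-up
of $\Spec\CC[[s,\tau]]$ at its closed point, with exceptional curve
$P$. The fibre $\{s=0\}$ is the nodal curve $\Spec R\cup P$. Map it to
$\cW_j$ by $\gamma$ and by a curve $\sigma$ through $\gamma(0)$. The
pull-back of $T_{\cW_j}$ has no $H^1$, since on $P$ it is an extension
of $\cO(-1)$ by a nef bundle. The map thus extends to all orders in
$s$, and then to $S$ by the existence theorem for maps to stacks
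(\cite{HR}). By Artin approximation (\cite{Art}), one may assume that
it is convergent near $P$, at the cost of changing $\gamma$ in an
arbitrarily high order.

The pull-back of $\cE_j$ contains $P$ with multiplicity $1$, and it
has degree $-1=P^2$ on $P$. Hence it equals $P$ near $P$. The
composite map to the affine variety $X$ descends to a holomorphic map
$\gamma_s(\tau)$ near $0\in\CC^2$ with $\gamma_0=\gamma$. For $s\ne0$
the disc $\gamma_s$ lifts to $\cW_j\setminus\cE_j$. So $\gamma$ is
smoothable by ($*$).
\end{proof}

\subsection{The semicontinuity theorem}

\begin{thm}\label{thm:semicontinuity}
There is an integer $k\ge1$ with the following property. Let
$(s,\tau)\mapsto\gamma_s(\tau)$ be a holomorphic map from a
neighbourhood of $0\in\CC^2$ to $X$, such that $\gamma_s(0)$ is
independent of $s$ and $J\circ\gamma_0\not\equiv0$. Let
$g_i(s,\tau,x)$ be finitely many polynomials in $x\in\CC^N$ with
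holomorphic coefficients, let $b_i$ be integers, and set
\[
 \cC_s:=\{\gamma\in X(R)\mid
 \ord_\tau g_i(s,\tau,\gamma(\tau))\ge b_i\text{ for all }i\}.
\]
Suppose that, for all small $s\ne0$,
\begin{enumerate}
\item at every point $\tau\ne0$, the contact orders of $\gamma_s$ with
the $\pi$-exceptional divisors are divisible by $k$, and
\item the germ of $\gamma_s$ at $0$ lies in a cell
$\cC_s'\subset\cC_s$ with $A(\cC_s')\le\alpha$.
\end{enumerate}
Then $A(\cC_0)\le\alpha$.
\end{thm}

\begin{proof}
If $J(\gamma_0(0))\ne0$, then $X$ is smooth at this point, and the
claim is the semicontinuity of fibre dimension in a jet space. Assume
that $e:=e(\gamma_0)>0$, and set $\rho:=\rho(\gamma_0)$. Take $k$ from
Proposition \ref{prop:smoothable}, and take $L\ge c_0+3$ with
$L\ge b_i+2$ for all $i$. Let $\cZ_s\subset\cK_e$ consist of the data
with $q(0)=0$ whose germ at $0$ lies in $\cC_s$. By (K2), the $\cZ_s$
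are the fibres of an analytic set over the $s$-disc. Let
$\xi_0\in\cZ_0$ be the datum of $\gamma_0$. By (K3), one has
$\sum_t\rho(\gamma_t)=\rho$ near $\xi_0$.

\smallskip\noindent\emph{Lower bound.}
Consider the germs of $\gamma_s$ at the zeros of $J$ in a small fixed
disc. Their datum tends to $\xi_0$ as $s\to0$. By (1) and Proposition
\ref{prop:smoothable}, the germs at points $t\ne0$ can be replaced by
nearby configurations of simple germs. This gives points
$\xi_s\in\cZ_s$ tending to $\xi_0$. Each consists of the germ of
$\gamma_s$ at $t_0=0$ and of simple germs at some points
$t_1,\dots,t_\mu$. Let $e_j,\rho_j$ be the invariants of the germ at
$t_j$.

Now vary the germ at $0$ in $\cC_s'$, vary $t_1,\dots,t_\mu$, and vary
each simple germ among the simple germs on the same component of
$\{J=0\}$. The latter form a cell with $A=1$. This yields an
irreducible family in $\cZ_s$ through $\xi_s$. For fixed $q$, the
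polynomial $u$ is equivalent to the collection of its $Le_j$-jets at
the $t_j$. Therefore
\[
 \dim_{\xi_s}\cZ_s\ge\mu+nLe-(\alpha+\rho_0)-\sum_{j=1}^\mu(1+\rho_j)
 =nLe-\alpha-\rho .
\]
By the semicontinuity of fibre dimension,
$\dim_{\xi_0}\cZ_0\ge nLe-\alpha-\rho$.

\smallskip\noindent\emph{Upper bound.}
Divide $\cZ_0$ near $\xi_0$ into finitely many pieces according to the
number $\mu$ of non-zero roots of $q$ and the invariants $e_j,\rho_j$
for $0\le j\le\mu$. By Lemma \ref{lem:hensel} and the choice of $L$,
the cylinder $z((\cC_0)_{e_0,\rho_0})$ is defined by a condition on
$Le_0$-jets. Its codimension is at least $A(\cC_0)+\rho_0$. Likewise,
for $j\ge1$, the cylinder $z(X(R)_{e_j,\rho_j})$ is defined by a
condition on $Le_j$-jets. Its codimension is at least $1+\rho_j$ by
Lemma \ref{lem:cylinders} (2). By (K1), each piece has dimension at
most
\[
 \mu+nLe-\bigl(A(\cC_0)+\rho_0\bigr)-\sum_{j=1}^\mu(1+\rho_j)
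 =nLe-A(\cC_0)-\rho .
\]
The two bounds give $A(\cC_0)\le\alpha$.
\end{proof}

\section{Shortening a valuation}\label{sec:shortening}

\subsection{A toroidal model for a family of ideals}
\label{sec:toroidal}

Let $P$ be an affine space and let $\fA_j$ be finitely many non-zero
ideals on $X\times P$. Blow up their pull-backs on $Y\times P$, and
apply weak toroidalisation (\cite[Thm.~1.1]{ADK}) to the projection to
$P$. This gives smooth varieties with snc divisors $(W,E=\sum E_i)$
and $(P',B)$, proper birational morphisms $W\to Y\times P$ and
$P'\to P$, and a compatible toroidal morphism $(W,E)\to(P',B)$. In
particular, the pull-back of $\Omega_{P'}(\log B)$ is a subbundle of
$\Omega_W(\log E)$. One may arrange that $W\setminus E$ is an open
subset of $\{J\ne0\}\times P$, and that $\fA_j\cO_W=\cO_W(-H_j)$ with
$H_j$ supported on $E$.

The pull-back of $\omega$ is a rational section of the $r$-th power of
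the relative log canonical bundle of $(W,E)\to(P',B)$. Write its
divisor as $r\Theta$; it is supported on $E$. For $\beta\in P(R)$ and
a vector $m$ of non-negative integers, let $\cC(\beta,m)$ be the set
of $\gamma\in X(R)$ such that $(\gamma,\beta)$ lifts to an arc on $W$
with contact vector $m$.

\begin{lemma}\label{lem:toroidal}
The set $\cC(\beta,m)$ is a finite union of cells, each having
$A=m\cdot\Theta$. On it, one has
$\ord_{(\gamma,\beta)}\fA_j=m\cdot H_j$.
\end{lemma}

\begin{proof}
The second claim is clear. For the first, take an affine open subset
of $W$ which meets only those $E_i$ with $m_i>0$, and on which they
have equations $\zeta_i$. Over $R$, adjoin invertible variables
$\zeta_i'$ with $\zeta_i=\tau^{m_i}\zeta_i'$. The result is a smooth
$R$-scheme whose $R$-points are the arcs in that open set with contact
vector $m$. Its sheaf of relative differentials is the pull-back of
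$\Omega_W(\log E)$. After shrinking the open set, it maps to the
analogous scheme for $(P',B)$, and this map is smooth by the subbundle
property. Let $\cU$ be the fibre over the lift of $\beta$. It is
smooth of relative dimension $n$ over $R$. On $\cU(R)$, the orders of
$J$ and $h$ are constant and $\omega$ has order $r\,m\cdot\Theta$. Now
apply Lemma \ref{lem:cylinders} (1).
\end{proof}

\subsection{The shortening theorem}

\begin{thm}\label{thm:shortening}
Consider a sequence of closed subsets $Z\subsetneq X$, of products
$\fa=\prod_{j=1}^{j_0}\fa_j^{c_j}$ with $j_0$ fixed, and of valuations
$v$ centred in $Z$ (the index of the sequence is suppressed). Write
$a(\cdot):=A_X(\cdot)-\sum_jc_j\,(\cdot)(\fa_j)$. Suppose that each
$c_j$ is positive, non-decreasing and bounded, that $a(v)$ is bounded
from above, and that $A_X(v)\to\infty$. Then, for infinitely many
members of the sequence, there is a valuation $v'$ centred in $Z$ such
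that $A_X(v')<A_X(v)$, and
\[
 a(v')\le a(v)\qquad\text{or}\qquad a(v')<0 .
\]
\end{thm}

\begin{proof}
Write $T:=A_X(v)$. Subsequences are taken freely, and $O(T)$ and
$o(T)$ refer to the sequence. Set
\[
 b_j:=\min\{v(\fa_j),\lfloor T/c_j\rfloor+1\},\qquad
 a^*:=T-\sum_jc_jb_j .
\]
Then $b_j=O(T)$, and $a^*$ is either equal to $a(v)$ or negative. It
suffices to find $v'$ with $A_X(v')<T$ such that $a(v')\le a^*$ or
$a(v')<0$.

\smallskip\noindent\emph{Step 1: a ball around a general arc.}
Take $\gamma$, $r_i$ and $\delta$ from Lemma \ref{lem:jets}. One may
assume that there are $d$ and $\varepsilon>0$ such that $r_i=o(T)$ for
$i\le d$ and $r_i\ge\varepsilon T$ for $i>d$. Set
$\ell:=\lfloor\varepsilon T\rfloor$ and
$\sigma:=r_1+\dots+r_d=o(T)$. Then
\begin{equation}\label{eq:delta}
 \delta(\ell)=d\ell-\sigma\qquad\text{and}\qquad
 \delta(\ell')\ge\max\{d\ell'-\sigma,\,0\}\quad\text{for all }\ell'.
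\end{equation}
Fix an integer $Q\ge1$ such that $Q\ell\ge b_j$ along the whole
sequence. Let $\cC$ be the cell given by Lemma \ref{lem:jets} (1).

\smallskip\noindent\emph{Step 2: a family of finite type.}
Let $P$ be the affine space of tuples $(p,(G_{ji}))$, where
$p\in\CC^N$ and the $G_{ji}$, for $1\le j\le j_0$ and $1\le i\le n$,
are polynomials of degree less than $Q$ in $N$ variables. On
$X\times P$ define
\[
 \fA_0:=(x_1-p_1,\dots,x_N-p_N),\qquad
 \fA_j:=\bigl(G_{j1}(x-p),\dots,G_{jn}(x-p)\bigr)+\fA_0^Q .
\]
Fix a model $(W,E)$ for these ideals as in Section \ref{sec:toroidal}.
It is the same for all members of the sequence.

At the point $\gamma(0)$, the ideal $\fa_j$ has the same integral
closure as a subideal generated by $n$ polynomials $f_{ji}$. Let
$\beta^*\in P(R)$ be given by $p=\gamma$ and by the Taylor polynomials
of the $f_{ji}$ at $\gamma$. For any arc $\gamma'$ with
$\gamma'(0)=\gamma(0)$, one then has
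\begin{equation}\label{eq:taylor}
 \ord_{(\gamma',\beta^*)}\fA_0=\ord(\gamma'-\gamma),\qquad
 \ord_{(\gamma',\beta^*)}\fA_j
 =\min\{\ord_{\gamma'}\fa_j,\;Q\ord(\gamma'-\gamma)\}.
\end{equation}
Note that a condition $\ord_{(\gamma',\beta)}\fA_j\ge b$ depends on
$\beta$ only modulo $\tau^b$.

\smallskip\noindent\emph{Step 3: the contact vector.}
Fix a non-zero function $G$ on $X\times P$ whose pull-back to $W$
vanishes on $E$. Let $\mathcal B$ be the set of $\beta\in P(R)$
congruent to $\beta^*$ modulo $\tau^{Q\ell}$. Then
$A(\cC\times\mathcal B)=O(T)$. The lc threshold of $G$ is positive. By
Lemma \ref{lem:cylinders} (2) for $X\times P$, the minimal order $b$
of $G$ on $\cC\times\mathcal B$ is therefore $O(T)$. Fix
$\beta\in\mathcal B$ for which it is attained.

The arcs $\gamma'\in\cC$ with $\ord_{(\gamma',\beta)}G\le b$ form a
non-empty open part of the cell $\cC$, which has the same $A$. This
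part is covered by the finitely many $\cC(\beta,m)$ with
$\sum m_i\le b$. By Lemma \ref{lem:toroidal}, there is thus a vector
$m=O(T)$ such that $\cC(\beta,m)$ contains an arc $\gamma_1\in\cC$ and
$m\cdot\Theta\le A(\cC)$. By \eqref{eq:delta} and \eqref{eq:taylor},
\[
 m\cdot\Theta\le T+d\ell-\sigma,\qquad
 m\cdot H_0\ge\ell,\qquad m\cdot H_j\ge b_j .
\]
Setting $\Lambda:=\Theta-dH_0-\sum_{j\ge1}c_jH_j$, one obtains
\begin{equation}\label{eq:cost}
 m\cdot\Lambda+\sigma\le a^* .
\end{equation}

\smallskip\noindent\emph{Step 4: shrinking the contact vector.}
The divisors $\Lambda$ decrease to a limit $\Lambda_\infty$. One may
assume that $m/T$ converges to a vector $\bar m$. Its support $\Sigma$
is non-empty since $m\cdot H_0\ge\ell$, and
$\bar m\cdot\Lambda_\infty\le0$ by \eqref{eq:cost}. Choose positive
integers $u_i$ for $i\in\Sigma$, and set $u_i:=0$ for
$i\notin\Sigma$, as follows.
\begin{enumerate}
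\item[(a)] If $\Lambda_\infty$ has coefficient $0$ along every $E_i$
with $i\in\Sigma$, take $u_i=1$.
\item[(b)] Otherwise one of these coefficients is negative, and the
$u_i$ are chosen such that $u\cdot\Lambda_\infty<0$.
\end{enumerate}
The number $w:=\min\{Q\ell,\min_{i\in\Sigma}m_i\}$ is at least a
positive constant times $T$. For a constant $\eta>0$, set
$M:=\lfloor\eta T\rfloor$ and
\[
 m_i':=Mu_i\quad(i\in\Sigma),\qquad m_i':=m_i\quad(i\notin\Sigma).
\]
Since $m'=\eta Tu+o(T)$, one can fix $\eta$ so small that eventually
\begin{equation}\label{eq:small}
 m_i'\le m_i\ \text{ for all }i,\qquad
 m'\cdot H_j\le w\ \text{ for all }j\ge0,\qquad
 m'\cdot\Theta<T .
\end{equation}
The vectors $m$ and $m'$ have the same support, so
$\ell':=m'\cdot H_0\ge1$.

\smallskip\noindent\emph{Step 5: a family of discs.}
Fix one member of the sequence. Lift $(\gamma_1,\beta)$ to $W$, and
choose holomorphic coordinates $\zeta$ at the centre of the lift such
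that the $E_i$ through this point are the $\{\zeta_i=0\}$. Write the
lift as $\zeta(\tau)$, and truncate its coordinates to polynomials in
an order higher than all $m_i$. Let $k$ be a multiple of the integer
of Theorem \ref{thm:semicontinuity} with $k\ge w$. Define
\[
 \zeta_i(s,\tau):=\zeta_i(\tau)\,\tau^{m_i'-m_i}\,(\tau-s)^{ku_i}
 \qquad(i\in\Sigma),
\]
and leave the other coordinates unchanged. This is a holomorphic map
to $W$ near $(s,\tau)=(0,0)$. Write its image in $X\times P$ as
$(\gamma^s(\tau),\beta^s(\tau))$, and set
\[
 \cC_s:=\{\gamma'\in X(R)\mid
 \ord_{(\gamma',\beta^s)}\fA_j\ge m'\cdot H_j
 \text{ for all }j\ge0\}.
\]

For $s\ne0$, the disc in $W$ meets $E$ only at $\tau=s$ and $\tau=0$.
At $\tau=s$ its contact vector is $ku$. As the $\pi$-exceptional
divisors pull back to divisors supported on $E$, condition (1) of
Theorem \ref{thm:semicontinuity} holds. At $\tau=0$ its contact vector
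is $m'$. Hence $\gamma^s\in\cC(\beta^s,m')\subset\cC_s$, and Lemma
\ref{lem:toroidal} gives condition (2) with $\alpha=m'\cdot\Theta$.
For $s=0$ the disc is not contained in $E$, so
$J\circ\gamma^0\not\equiv0$. Therefore
\[
 A(\cC_0)\le m'\cdot\Theta .
\]

\smallskip\noindent\emph{Step 6: conclusion.}
For $i\in\Sigma$, both $\zeta_i(0,\tau)$ and $\zeta_i(\tau)$ vanish to
order at least $w$. Hence
$\beta^0\equiv\beta\equiv\beta^*\bmod\tau^w$. By \eqref{eq:small} and
\eqref{eq:taylor}, every arc of $\cC_0$ is congruent to $\gamma$
modulo $\tau^{\ell'}$ and satisfies $\ord\fa_j\ge m'\cdot H_j$. Lemma
\ref{lem:jets} (2) gives a valuation $v'$ centred in $Z$ with
\[
 v'(\fa_j)\ge m'\cdot H_j\qquad\text{and}\qquad
 A_X(v')\le m'\cdot\Theta-\delta(\ell').
\]
By \eqref{eq:delta} and \eqref{eq:small}, it follows that
$A_X(v')<T$ and $a(v')\le m'\cdot\Lambda+\sigma$.

In case (a), the coefficients of $\Lambda\ge\Lambda_\infty$ indexed by
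$\Sigma$ are non-negative. So $m'\cdot\Lambda\le m\cdot\Lambda$, and
$a(v')\le a^*$ by \eqref{eq:cost}. In case (b), one has
$m'\cdot\Lambda+\sigma=\eta T\,(u\cdot\Lambda_\infty)+o(T)$, which is
eventually negative.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Boundedness of the computing divisors}
\label{sec:proof-bounded}

Now let $X$ be any normal variety of dimension $n$. By \cite{BCHM},
there is a projective birational morphism $X'\to X$ such that $X'$ is
$\QQ$-factorial and terminal and $K_{X'}$ is nef over $X$. The group
of Weil divisors on $X'$ modulo Cartier divisors is finitely generated
(\cite[Lemma 1.1]{Kawamata}), and hence finite. Let $r$ be its order.
Write the pull-back of $K_X+\Delta$ as $K_{X'}+\Delta'$.

\begin{lemma}\label{lem:dcc}
If the coefficients of $\Delta$ lie in a DCC set $I$, then $\Delta'$
is effective, and its coefficients lie in a DCC set depending only on
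$X'\to X$ and $I$.
\end{lemma}

\begin{proof}
Consider the exceptional divisors with a given image $V\subset X$, and
use descending induction on $\dim V$. Cut $X'$ by $\dim V$ general
hyperplanes from $X$ and by $n-\dim V-2$ general hyperplanes of $X'$.
This gives a smooth surface in the smooth locus of $X'$. Its curves
$C_i$ over a point of $V$ are cut out by the divisors under
consideration. Their intersection matrix $M$ is negative definite, has
non-negative entries off the diagonal, and does not depend on the
general choice. So $-M^{-1}$ is a fixed rational matrix with
non-negative entries.

Let $\Delta''$ be obtained from $\Delta'$ by removing these divisors.
Since $(K_{X'}+\Delta')\cdot C_i=0$, their coefficients are the
entries of $-M^{-1}\bigl((K_{X'}+\Delta'')\cdot C_i\bigr)_i$. By
induction, the components of $\Delta''$ which meet the $C_i$ have
non-negative coefficients in a DCC set. Their intersection numbers
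with the $C_i$, as well as the numbers $K_{X'}\cdot C_i$, are
non-negative integers. The claim follows, as finite sums of elements
of a DCC subset of $\RR_{\ge0}$ again satisfy the DCC.
\end{proof}

Replace each component $cD$ of $\Delta'$ by $\cO_{X'}(-rD)^{c/r}$.
Every triple on $X$ with coefficients in $I$ then has the same
function $a(\cdot)$ as a triple $(X',0,\fa')$ with exponents in a
fixed DCC set $I'$.

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
As $X'$ is klt, one has $A_{Y_0}\le C_1A_{X'}$ for some constant
$C_1$. It thus suffices to bound $A_{X'}$ for the triples $(X',0,\fa)$
with exponents in $I'$. Suppose that there is no bound. Then there is
a sequence of data $(Z,\fa,v)$ such that $v$ has the least $A_{X'}(v)$
among the valuations computing $\mld_Z(X',0,\fa)$, and
$A_{X'}(v)\to\infty$.

Blowing up points on a fixed resolution, one finds a constant $C_2$
such that every closed point of $X'$ is the centre of a valuation with
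$A_{X'}\le C_2$. Hence $a(v)\le C_2$. Moreover, the sum of those $c_j$
with $v(\fa_j)>0$ is eventually at most $C_2$, for otherwise one of
these valuations would compute the mld. So the number of such factors
is bounded, and so are their exponents. After passing to a
subsequence, this number is constant and the exponents are
non-decreasing. One may also assume that the centre of $v$ meets a
fixed affine open subset of $X'$ on which $rK_{X'}$ is trivial.

Apply Theorem \ref{thm:shortening} to these factors on this open set.
The other factors do not change $a(v)$ and can only lower $a(v')$. So
$v'$ computes the mld and $A_{X'}(v')<A_{X'}(v)$, which is a
contradiction. Finally, if $m\cdot\ord_E$ computes the mld, then so
does $\ord_E$.
\end{proof}

\subsection{The ACC and ideal-adic semicontinuity}
\label{sec:proof-acc}

\begin{proof}[Proof of Theorem \ref{thm:acc}]
By the preceding proof, the mld is computed by a divisor $E$ for which
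$A_{X'}(\ord_E)$ lies in a fixed finite subset of $\frac1r\ZZ$. Let
$C'$ be the maximum of that set. The number $a(\ord_E)$ is
$A_{X'}(\ord_E)$ minus a finite sum of elements of $I'$. Such numbers
satisfy the ACC, which proves (1).

For (2), take $l>C'/\min I$, and let $E$ be as above for
$\prod\fa_j^{c_j}$. Since $\ord_E\mathcal I_Z\ge1$, one has
$\min\{\ord_E\fa_j,l\}=\min\{\ord_E\fb_j,l\}$. If all these minima are
less than $l$, then $a(\ord_E)$ is the same for both triples.
Otherwise it is negative for both, as $A_{X,\Delta}(\ord_E)\le C'$.
The mld of the second triple is therefore at most that of the first,
and equality follows by symmetry.

For (3), suppose that $0<t_1<t_2<\dotsb$ are such thresholds, and
choose $t_i'\in(t_i,t_{i+1})$. The set $I\cup\{t_i'\}_i$ satisfies the
DCC. Hence, for the $i$-th triple $(X,\Delta,\fa\fb^{t_i'})$, there is
a divisor $E$ centred in $Z$ with bounded $A_{X'}(\ord_E)$ and with
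log discrepancy less than $\alpha$. With $a(\cdot)$ taken for
$(X,\Delta,\fa)$, one gets
\[
 t_i\le\frac{a(\ord_E)-\alpha}{\ord_E\fb}<t_i' .
\]
These fractions increase strictly. But their numerators lie in an ACC
set and their denominators are positive integers. This is a
contradiction.
\end{proof}

\subsection{Bounded families}\label{sec:families}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Given $b\in B$ and $\fa=\prod\fa_j^{c_j}$ on $\cX_b$, let
$\tilde\fa_j$ be the preimage of $\fa_j$ in $\cO_\cX$, and set
$\tilde\fa:=(\fm_b\cO_\cX)^{\dim B}\prod\tilde\fa_j^{c_j}$. Let
$\cY\to\cX$ be a simultaneous log-resolution, with crepant
sub-boundary $\Gamma$. Locally analytically along $\cY_b$, the pair
$(\cY,\Gamma)$ is the product of $(\cY_b,\Gamma_b)$ with $B$, and
$\tilde\fa_j$ becomes $\fa_j+\fm_b$.

Fix a contact vector with $\Gamma$ and integers $p\ge1$ and
$b_j\le p$. Consider the cylinder of arcs on $\cY$ centred over
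$Z\subsetneq\cX_b$ which have this contact vector and satisfy
$\ord\fm_b\ge p$ and $\ord\tilde\fa_j\ge b_j$. It is locally the
product of a cylinder of codimension $p\dim B$ with the corresponding
cylinder on $\cY_b$, given by $\ord\fa_j\ge b_j$.

Now use the correspondence between valuations and cylinders on smooth
varieties (\cite{ELM}). Every valuation $\tilde v$ on $\cX$ centred in
$Z$ yields a valuation $v$ on $\cX_b$ centred in $Z$, with
$a(v)\le a(\tilde v)$ and $A_{\cY_b}(v)\le A_\cY(\tilde v)$.
Conversely, taking $p$ large, every $v$ yields a $\tilde v$ with
$a(\tilde v)\le a(v)$. Hence
\[
 \mld_Z(\cX_b,\cD_b,\fa)=\mld_Z(\cX,\cD,\tilde\fa),
\]
and all the claims follow from Theorems \ref{thm:bounded} and
\ref{thm:acc} for the fixed variety $\cX$.
\end{proof}

\end{document}
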